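\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Orthogonality catastrophe for interacting impurities]{The orthogonality catastrophe\\ for interacting impurities}
\author{Claude}
\date{Autonomous unpublished manuscript}

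\begin{abstract}
We study the ground states $\Psi_L$, $\Psi_L'$ of a Fermi gas in a box of length $L$ in the presence of two different impurities, at which the electrons interact with arbitrary strength. Let $\xi$, $\xi'$ be the vectors of charges displaced by the impurities. For a general local interaction conserving the charge in each channel we prove
$$
|\langle\Psi_L,\Psi_L'\rangle|^2\leq L^{-|\xi-\xi'|^2+o(1)}
$$
for almost all Fermi energies. For the Anderson impurity model in the wide band limit we prove the matching lower bound, for all level energies and all values of the interaction $U$, and we show that the same exponent governs the X-ray edge singularity. This confirms, for that model, the form of Anderson's orthogonality catastrophe predicted by Yamada and Yosida.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation from mathematical physics}
Anderson \cite{A2,A3} discovered that a local change of the potential acting on a Fermi gas makes the new ground state asymptotically orthogonal to the old one. In a box of size $L$ he predicted
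$$
|\langle\Psi_L,\Psi_L'\rangle|^2\approx L^{-\gamma},\qquad
\gamma=\pi^{-2}\sum_\alpha(\delta_\alpha-\delta_\alpha')^2,
$$
where $\delta_\alpha$, $\delta'_\alpha$ are the phase shifts at the Fermi energy. The same exponent appears in X-ray spectra \cite{ND}. For non-interacting electrons, upper bounds on the overlap were proved in \cite{GKM,GKMO}, two-sided bounds with different exponents in \cite{KOS}, and the exact exponent for a point potential in \cite{Ge}.

Many applications of the catastrophe, starting with the Kondo problem, concern electrons that interact at the impurity. The basic example is Anderson's impurity model \cite{A1},
\begin{equation}\label{eq:aim}
H=\sum_{k,\alpha}k\,c_{k\alpha}^*c_{k\alpha}
+\sqrt{\frac{2\Gamma}{L}}\sum_{k,\alpha}(c_{k\alpha}^*d_\alpha+d_\alpha^*c_{k\alpha})
+\epsilon_\uparrow n_\uparrow+\epsilon_\downarrow n_\downarrow+Un_\uparrow n_\downarrow ,
\end{equation}
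where $\alpha=\uparrow,\downarrow$ and $n_\alpha=d_\alpha^*d_\alpha$. Yamada and Yosida \cite{YY} argued, by perturbation theory, that the catastrophe survives the interaction and that its exponent is determined by the charges $\xi_\alpha$ which the impurity displaces:
\begin{equation}\label{eq:yy}
\gamma=\sum_\alpha(\xi_\alpha-\xi_\alpha')^2 .
\end{equation}
Weichselbaum, M\"under and von Delft \cite{WMD} tested \eqref{eq:yy} numerically for several strongly interacting models with conserved channels. The formula is used to interpret optical experiments on quantum dots \cite{Lat}. We know of no proof of it, or of either inequality in it, for a strongly interacting impurity of this kind. Among related results, Orso \cite{Or} derives the exponent for an integrable mobile impurity from the Bethe ansatz, and \cite{BG,ABC} obtain approximations to ground states of general impurity models.

In this paper we prove the upper bound on the overlap with the exponent \eqref{eq:yy} for a general local interaction. For the model \eqref{eq:aim} we prove that, for any two choices of $(\epsilon_\uparrow,\epsilon_\downarrow,U)\in\R^3$,
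$$
\lim_{L\to\infty}\frac{\ln|\langle\Psi_L,\Psi_L'\rangle|^2}{\ln L}
=-(\xi_\uparrow-\xi_\uparrow')^2-(\xi_\downarrow-\xi_\downarrow')^2,
\qquad \xi_\alpha=\lim_{L\to\infty}\langle\Psi_L,n_\alpha\Psi_L\rangle .
$$
We use neither integrability nor any smallness or Fermi liquid hypothesis.

\subsection{Motivation from operator theory}
Without interaction, the squared overlap is a determinant $\det(I-\Pi)$, where $\Pi$ is a product of one-particle spectral projections. Frank and Pushnitski \cite{FP} found the limiting eigenvalue density of a regularised $\Pi$ by reducing the problem to Hankel operators. This density bounds the determinant from above. It cannot bound it from below, since it does not detect a single eigenvalue close to $1$.

With interaction there is no determinant, and the relevant object is the product of two \emph{many-body} spectral projections. Two features of the one-particle theory persist. The exponent is expressed through a many-body version of the spectral shift function. Moreover, for \eqref{eq:aim} both bounds come from one positive Hankel form, whose kernel behaves like $(\tau+\tau')^{-2}$.

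\subsection{Notation}
We write $|\cdot|$ for the Euclidean norm in $\R^m$. Always $L\geq1$, and
$$
\mathbb K_L=\tfrac{2\pi}{L}(\Z+\tfrac12),\qquad q_j=2\pi j/L,\quad j=1,2,\dots
$$
Constants $C$ may change from line to line. They are independent of $L$ unless $L$ is declared fixed.

\section{Main results}

\subsection{Assumptions}
The gas consists of $m$ channels $\alpha=1,\dots,m$, with fermionic annihilation operators $c_{k\alpha}$, $k\in\mathbb K_L$, and fields
$$
\psi_\alpha(x)=L^{-1/2}\sum_k e^{ikx}c_{k\alpha},\qquad |x|\leq L/2 .
$$
This is the customary description of partial waves with linearised dispersion. The impurity consists of finitely many further fermionic orbitals, each assigned to a channel. We use the Fock space in whose vacuum exactly the levels $k<0$ are filled, and put
$$
H_0=\sum_\alpha\Bigl(\sum_{k>0}k\,c^*_{k\alpha}c_{k\alpha}+\sum_{k<0}|k|\,c_{k\alpha}c^*_{k\alpha}\Bigr).
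$$
Let $Q_\alpha$ be the number of electrons of channel $\alpha$ on the impurity, and $N_\alpha$ the total charge of that channel, counted from the vacuum. We fix the values of all $N_\alpha$, independently of $L$, and call the resulting subspace $\cH$.

\begin{assumption}\label{ass}
The interaction $V$ is a self-adjoint polynomial, independent of $L$, in the impurity operators, in operators $\int_{-L/2}^{L/2}g(x)\psi^*_\alpha(x)\,dx$, and in their adjoints. Each $g$ satisfies $(1+|x|)^pg\in L^2(\R)$ for all $p$. Each monomial commutes with all $N_\alpha$.
\end{assumption}

This covers the Anderson and Kondo models with smooth hybridisation, the interacting resonant level model, and multi-orbital models with conserved channels. The operator $H=H_0+V$ in $\cH$ has compact resolvent. We denote its lowest eigenvalue by $E_L(V)$ and the corresponding spectral projection by $P_L(V)$.

Given functions $u=(u_1,\dots,u_m)$, let $V[u]$ arise from $V$ by the substitution $\psi_\alpha^*(x)\mapsto e^{u_\alpha(x)}\psi_\alpha^*(x)$, $\psi_\alpha(x)\mapsto e^{-u_\alpha(x)}\psi_\alpha(x)$. Moving the Fermi energies of the channels from $0$ to $\mu\in\R^m$ amounts to replacing $V$ by
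$$
V_\mu=V[-i\mu x]-\mu\cdot Q .
$$

\begin{lemma}\label{lem:limit}
The limit $e(V)=\lim_{L\to\infty}E_L(V)$ exists. There is a $C$ such that $\mu\mapsto E_L(V_\mu)-C|\mu|^2$ is concave for every $L$.
\end{lemma}

We prove this in Section~\ref{sec:limit}. We call $V$ \emph{regular} if $\mu\mapsto e(V_\mu)$ is differentiable at $0$, and in this case we define the \emph{displaced charge}
$$
\xi(V)=-\nabla_\mu e(V_\mu)\big|_{\mu=0}\in\R^m .
$$
Since $e(V_\mu)$ is the contribution of the impurity to the grand potential, this is the thermodynamic definition of its contribution to the particle numbers. By Lemma~\ref{lem:limit}, $V_\mu$ is regular for almost every $\mu$.

\subsection{The upper bound}

\begin{theorem}\label{thm:gen}
Let $V$, $V'$ satisfy Assumption~\ref{ass} and be regular. Then
$$
\limsup_{L\to\infty}\frac{\ln\|P_L(V)P_L(V')\|^2}{\ln L}\leq-|\xi(V)-\xi(V')|^2 .
$$
\end{theorem}

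\noindent\textit{Discussion.}
\begin{enumerate}[(1)]
\item The proof needs differentiability along one line only. Take this line to be the diagonal of $\R^m$. Then, for all but countably many values of a Fermi energy common to all channels, one obtains the bound with the exponent $\Delta^2/m$, where $\Delta$ is the difference of the total displaced charges.
\item No lower bound holds in this generality, because a further symmetry can make the overlap vanish identically.
\end{enumerate}

\subsection{The exact exponent for the Anderson model}\label{sec:model}
We now let each channel have one impurity orbital $d_\alpha$, coupled as in \eqref{eq:aim} with a fixed $\Gamma>0$. The coupling has infinite band width, so we first define the model.

On $\ell^2(\mathbb K_L)\oplus\mathbb C e_d$ consider the operator with diagonal entries $k$ and $1$, and with entries $\sqrt{2\Gamma/L}$ between $e_d$ and the levels $|k|<\Omega$. By the Schur complement formula, as $\Omega\to\infty$ it converges in the norm resolvent sense to a self-adjoint operator $h$ with cyclic vector $e_d$. The spectral measure $\rho_L$ of $e_d$ is given by
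\begin{equation}\label{eq:g}
g_L(z):=\int\frac{d\rho_L(\lambda)}{\lambda-z}=\frac1{1-z-\Gamma\tan(zL/2)} .
\end{equation}
Thus $h$ has one eigenvalue in each gap of $\mathbb K_L$, and $0$ is not an eigenvalue. As $L\to\infty$, $\rho_L$ converges weakly to a Cauchy distribution.

In this model, $H_0\geq0$ denotes the second quantisation of $m$ copies of $h$. It acts in the Fock space in whose vacuum $\Phi$ the negative levels of $h$ are filled, and $H_0\Phi=0$. We let $\cH$ be the subspace in which each channel has the same charge as in $\Phi$. With $d_\alpha=c_\alpha(e_d)$, $n_\alpha=d_\alpha^*d_\alpha$ and $n=(n_1,\dots,n_m)$, we put
$$
H=H_0+V(n)\quad\text{in }\cH,\qquad V:\{0,1\}^m\to\R\ \text{ arbitrary.}
$$
The model \eqref{eq:aim} is the case $m=2$, $V=(\epsilon_\uparrow-1)n_\uparrow+(\epsilon_\downarrow-1)n_\downarrow+Un_\uparrow n_\downarrow$. Here $V_\mu=V-\mu\cdot n$. Lemma~\ref{lem:limit} remains true, with $C=0$, and we define regularity and $\xi(V)$ as before.

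\begin{theorem}\label{thm:aim}
Let $V,V'$ be real functions on $\{0,1\}^m$.
\begin{enumerate}[\rm(i)]
\item The operators $H$, $H'$ have non-degenerate ground states $\Psi_L$, $\Psi_L'$ (which we normalise).
\item Let $V$ and $V'$ be regular, and put $\xi=\xi(V)$, $\xi'=\xi(V')$. Then $\langle\Psi_L,n\Psi_L\rangle\to\xi$ and
\begin{equation}\label{eq:main}
|\langle\Psi_L,\Psi_L'\rangle|^2=L^{-|\xi-\xi'|^2+o(1)},\qquad L\to\infty .
\end{equation}
More generally, $Z_L(t)=\langle\Psi_L',e^{-t(H-E_L(V))}\Psi_L'\rangle$ satisfies
\begin{equation}\label{eq:xray}
\frac{\ln Z_L(t)}{\ln\min\{t,L\}}\to-|\xi-\xi'|^2\qquad\text{as }\min\{t,L\}\to\infty .
\end{equation}
\item If $m\leq2$, then every $V$ is regular.
\end{enumerate}
\end{theorem}

\noindent\textit{Discussion.}
\begin{enumerate}[(1)]
\item By (iii), formulas \eqref{eq:main} and \eqref{eq:xray} hold for \eqref{eq:aim} without any hypothesis. The exponent is non-zero whenever $H'$ arises from $H$ by a non-zero shift of the levels (Remark~\ref{rem:pos}).
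\item For $U=0$, the number $\pi\xi_\alpha=\operatorname{arccot}(\epsilon_\alpha/\Gamma)$ is the phase shift, and \eqref{eq:main} is Anderson's formula. For $U\neq0$ the sum rule of \cite{La} gives $\pi\xi_\alpha$ the same meaning. We do not use it.
\item The function $Z_L$ is the Laplace transform of the distribution of the energy deposited by the sudden switch from $H'$ to $H$. Thus \eqref{eq:xray} is the X-ray edge law for an interacting impurity.
\item We do not remove the $o(1)$ in \eqref{eq:main}, and we do not treat irregular $V$ for $m\geq3$. Both theorems use the equal spacing of $\mathbb K_L$. We make no claim about Schr\"odinger operators in boxes of general shape.
\end{enumerate}

\subsection{Key ideas in the proofs}
It has been known since \cite{Sch} that the catastrophe can be attributed to density waves of low energy. Our starting observation is that an exponential of their annihilation operators acts on the interaction as a small, slowly decaying shift of the Fermi energy. Exponential moments of these waves are therefore controlled by the first derivative of the ground state energy alone, at any coupling. Together with the Cauchy--Schwarz inequality this gives Theorem~\ref{thm:gen}.

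For the lower bound we use the representation of the impurity by a Coulomb gas on the time axis, which goes back to \cite{AY,Ha}. For the spin boson model, representations of this type have been used to study ground states and their vacuum overlaps \cite{Sp,BHKP}. We take two independent paths, one for $H$ and one for $H'$, and exchange them on an interval. All local terms cancel, and the cost of the exchange is an explicit Hankel form in the difference of the paths. The ergodic theorem evaluates this form to leading order. The same exchange gives (i). It also gives (iii), through the entropy--energy argument of Thouless \cite{Th}, of which rigorous versions for Ising chains are in \cite{SS,ACCN}.

\subsection{The structure of the paper}
Section~\ref{sec:limit} applies to both models. Theorem~\ref{thm:gen} is proved in Section~\ref{sec:gen}. The rest of the paper concerns the Anderson model. Section~\ref{sec:apriori} contains operator estimates, Section~\ref{sec:gas} the Coulomb gas, and Section~\ref{sec:measure} the path measure of the ground state. Theorem~\ref{thm:aim} is completed in Section~\ref{sec:final}.

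\section{Proof of Lemma~\ref{lem:limit}}\label{sec:limit}

\begin{proof}[Proof of Lemma~\ref{lem:limit}]
The second derivatives of $\mu\mapsto V_\mu$ are bounded in norm, uniformly in $L$ and $\mu$, and they vanish in the Anderson model. The concavity follows from the variational principle.

To treat both models at once, let $h$ stand for multiplication by $k$ in the general model. Then $V$ is a fixed polynomial in impurity operators and in finitely many $c_\alpha(u_i)$, $c_\alpha^*(u_i)$. The measures $\langle u_i,\1_{(\cdot)}(h)u_{i'}\rangle$ converge weakly, as $L\to\infty$, to finite absolutely continuous measures.

Fix $\eps>0$ and restrict each $u_i$ to the spectral set $\{\eps<|\lambda|<1/\eps\}$ of $h$. This changes $V$ in norm by an amount whose upper limit in $L$ tends to zero with $\eps$. Next, split this set into finitely many intervals $A$ of length at most $\eps^2$, and replace $h$ by a constant from $A$ on each of them. The new free Hamiltonian lies between $(1-\eps)H_0$ and $(1+\eps)H_0$, so the ground state energy changes by $O(\eps)$.

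Apart from the impurity, the interaction now involves only the finitely many orbitals $\1_A(h)u_i$. Without the charge constraint, the lowest eigenvalue is a continuous function of their Gram matrix, and so it converges as $L\to\infty$. To restore the constraint, put a bounded number of particles or holes into the uncoupled levels nearest to $0$. For fixed $\eps$ this costs $O(1/L)$. Letting $\eps\to0$, we obtain $\limsup E_L(V)=\liminf E_L(V)$.
\end{proof}

For $1\leq t\leq\infty$ we put
\begin{equation}\label{eq:f}
\cS=\{j:1/t<q_j\leq1\},\qquad f(\tau)=\frac{2\pi}L\sum_{j\in\cS}e^{-q_j\tau},\qquad
\Lambda=\int_0^\infty f=\sum_{j\in\cS}\frac1j .
\end{equation}
Then $0\leq f(\tau)\leq\min\{1,1/\tau\}$ and $\Lambda=\ln\min\{t,L\}+O(1)$. For finite $t$ we also have
\begin{equation}\label{eq:sums}
\sum_{q_j\leq1/t}\frac{q_jt}{j}\leq1,\qquad \sum_{q_j>1/t}\frac{e^{-q_jt/2}}j\leq2 .
\end{equation}

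\begin{lemma}\label{lem:int}
Let $V$ be regular and $v\in\R^m$. As $\min\{t,L\}\to\infty$, uniformly in $T>0$,
$$
\int_0^T\bigl(E_L(V)-E_L(V_{f(\tau)v})\bigr)d\tau\leq v\cdot\xi(V)\int_0^Tf+o(\Lambda).
$$
\end{lemma}

\begin{proof}
For a suitable $C$ the function $\phi_L(s)=E_L(V)-E_L(V_{sv})-s\,v\cdot\xi(V)+Cs^2$ is convex and vanishes at $0$. Its limit as $L\to\infty$ is $o(s)$. Given $\eps>0$, choose $s_0\in(0,1)$ with $\lim_L\phi_L(s_0)<\eps s_0$. By convexity, $\phi_L(s)\leq\eps s$ on $[0,s_0]$ for large $L$. Further, $\phi_L\leq C$ on $[0,1]$, and $f(\tau)>s_0$ only if $\tau<1/s_0$. Hence $\int_0^T\phi_L(f(\tau))\,d\tau\leq\eps\Lambda+C/s_0$.
\end{proof}

\section{The upper bound for a general interaction}\label{sec:gen}

We use the following standard facts \cite{ML,DS}. The operators
$$
a_{j\alpha}=j^{-1/2}\sum_kc^*_{k-q_j,\alpha}c_{k\alpha},\qquad j\geq1,
$$
form a Fock representation of the canonical commutation relations on each charge sector of the gas, and
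$$
[H_0,a_{j\alpha}]=-q_ja_{j\alpha},\qquad [a_{j\alpha},\psi^*_\alpha(x)]=j^{-1/2}e^{-iq_jx}\psi_\alpha^*(x),
$$
with the opposite sign for $\psi_\alpha(x)$. They commute with the other channels and with the impurity operators.

Take $t=\infty$ in \eqref{eq:f}. For $v\in\R^m$ and $\tau\geq0$ define
$$
F_\tau(x)=\sum_{j\in\cS}\frac{e^{-q_j(\tau+ix)}}j,\qquad
b(\tau)=\sum_{j\in\cS}\frac{e^{-q_j\tau}}{\sqrt j}\sum_\alpha v_\alpha a_{j\alpha}+F_\tau(0)\,v\cdot Q .
$$
This is a multiple of a single annihilation operator plus a bounded self-adjoint operator commuting with it. Let $\mathcal D\subset\cH$ be the span of the eigenvectors of $H_0$. Then $e^{b(\tau)}$ is a closed operator with core $\mathcal D$, and it is the adjoint of $e^{b(\tau)^*}|_{\mathcal D}$. Put $b=b(0)$ and $A=\frac12(b+b^*)$. Since $[b,b^*]=|v|^2\Lambda$, the operators $e^A$ and $e^b$ have the same domain, and
\begin{equation}\label{eq:bch}
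\|e^{A}\varphi\|^2=e^{|v|^2\Lambda/2}\|e^{b}\varphi\|^2 .
\end{equation}

\begin{lemma}\label{lem:soft}
If $V$ is regular, then $\|e^{b}P_L(V)\|\leq\exp(\Lambda\,v\cdot\xi(V)+o(\Lambda))$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Conjugation by $e^{b(\tau)}$ multiplies $\psi^*_\alpha(x)$ by $e^{v_\alpha F_\tau(x)}$ and the impurity creation operators of channel $\alpha$ by $e^{v_\alpha F_\tau(0)}$. It multiplies annihilation operators by the inverse factors. Every monomial of $V$ is neutral, so with $u_\tau=F_\tau-F_\tau(0)$ we get the first of the identities
\begin{align*}
e^{b(\tau)}V&=V[vu_\tau]\,e^{b(\tau)},\\
e^{b(\tau)}e^{-sH_0}&=\exp\Bigl(-\int_\tau^{\tau+s}(H_0-f(\tau')\,v\cdot Q)\,d\tau'\Bigr)e^{b(\tau+s)}.
\end{align*}
The second one follows from $\partial_\tau F_\tau(0)=-f(\tau)$. Both are verified by power series between vectors of $\mathcal D$, and they extend by closure. Inserting them into the Dyson series for $e^{-TH}$, we find
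\begin{equation}\label{eq:intertwine}
e^{b}e^{-TH}\varphi=\mathcal U(T)e^{b(T)}\varphi,\qquad\varphi\in\mathcal D,
\end{equation}
where $\mathcal U(T)$ is the ordered exponential over $[0,T]$ of $-H(\tau)$, with
$$
H(\tau)=H_0+V[vu_\tau]-f(\tau)\,v\cdot Q .
$$

We compare $H(\tau)$ with $H_0+V_{f(\tau)v}$. We have
\begin{gather*}
|u_\tau(x)+ixf(\tau)|\leq\frac{x^2}2\sum_{j\in\cS}\frac{q_j^2}je^{-q_j\tau}\leq\frac{Cx^2}{(1+\tau)^2},\\
|\re u_\tau(x)|\leq\sum_{j\in\cS}\frac{\min\{2,q_j|x|\}}j\leq2\ln(1+|x|)+C .
\end{gather*}
Hence $|e^{\pm v_\alpha u_\tau(x)}-e^{\mp iv_\alpha f(\tau)x}|\leq C(1+|x|)^C(1+\tau)^{-2}$. By the decay of the functions $g$,
$$
\|H(\tau)-H_0-V_{f(\tau)v}\|\leq C(1+\tau)^{-2}.
$$
Therefore $\|\mathcal U(T)\|\leq C\exp(-\int_0^TE_L(V_{f(\tau)v})\,d\tau)$. Multiply \eqref{eq:intertwine} by $e^{TE_L(V)}$, apply Lemma~\ref{lem:int}, and let $T\to\infty$. Since $e^{b(T)}\varphi\to\varphi$ and $e^b$ is closed, we obtain
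$$
\|e^bP_L(V)\varphi\|\leq e^{\Lambda v\cdot\xi(V)+o(\Lambda)}\|\varphi\|
$$
for all $\varphi$ in the dense set $\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Write $\xi=\xi(V)$, $\xi'=\xi(V')$. We apply \eqref{eq:bch} and Lemma~\ref{lem:soft} to $(V,v)$ and to $(V',-v)$:
$$
\|P_L(V)P_L(V')\|^2\leq\|e^AP_L(V)\|^2\|e^{-A}P_L(V')\|^2
\leq e^{\Lambda(|v|^2+2v\cdot(\xi-\xi'))+o(\Lambda)} .
$$
Now take $v=\xi'-\xi$ and recall that $\Lambda=\ln L+O(1)$.
\end{proof}

\section{Estimates for the Anderson model}\label{sec:apriori}

From here on we work with the model of Section~\ref{sec:model}. We write $E=E_L(V)$, $K=H-E$ and $P=P_L(V)$. For $\eta\in\{0,1\}^m$, let $\chi_\eta$ be the projection onto $\{n=\eta\}$.

\begin{lemma}\label{lem:apriori}
There is a $C$, depending only on $m$, $\Gamma$ and an upper bound for $\|V\|$, such that
\begin{enumerate}[\rm(i)]
\item $\|[e^{-\tau K},n_\alpha]\|\leq C\tau^{1/2}$ for $\tau>0$;
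\item $\|\chi_\eta\Psi\|\geq1/C$ for every $\eta$ and every normalised ground state $\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $\tau\leq1$. Put $\Omega=1/\tau$. By \eqref{eq:g},
$$
\int\frac{\lambda^2\,d\rho_L(\lambda)}{\lambda^2+\Omega^2}=1-\Omega\im g_L(i\Omega)\leq\frac C\Omega .
$$
So $u=\1_{[-\Omega,\Omega]}(h)e_d$ satisfies $\|e_d-u\|\leq C\Omega^{-1/2}$ and $\|hu\|\leq C\Omega^{1/2}$. For $\tilde n=c_\alpha^*(u)c_\alpha(u)$ this gives $\|n_\alpha-\tilde n\|\leq C\Omega^{-1/2}$ and $\|[H,\tilde n]\|\leq C\Omega^{1/2}$. It remains to use $\|[e^{-\tau K},\tilde n]\|\leq\tau\|[H,\tilde n]\|$.

(ii) We fix the occupations one at a time. Let $r$ be the projection onto $\{n_\beta=\eta_\beta\text{ for }\beta<\alpha\}$, and suppose that $\|r\Psi\|\geq1/C$. Assume $\eta_\alpha=0$. For $\Omega>2\|V\|$ let $u=\1_{(\Omega,\infty)}(h)e_d$ and $\varrho=\|u\|^2$. The measures $\rho_L$ depend weakly continuously on $L\in[1,\infty]$ and each of them charges $(\Omega,\infty)$. Hence $\varrho$ is bounded below uniformly in $L$.

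If $\varphi$ is a normalised eigenvector of $h$ with eigenvalue $\lambda>\Omega$, then
$$
(H-E+\lambda)c_\alpha(\varphi)\Psi=[V,c_\alpha(\varphi)]\Psi,\qquad
\|[V,c_\alpha(\varphi)]\|\leq2\|V\|\,|\langle\varphi,e_d\rangle| .
$$
On the whole Fock space $H-E\geq-2\|V\|$. Expanding $u$ in eigenvectors, we get $\|c_\alpha(u)\Psi\|\leq2\|V\|\varrho/(\Omega-2\|V\|)$. The anticommutation relations give
$$
\varrho\, r\Psi=c_\alpha(u)d_\alpha^*r\Psi+d_\alpha^*r\,c_\alpha(u)\Psi,
$$
and so
$$
\|(1-n_\alpha)r\Psi\|=\|d_\alpha^*r\Psi\|\geq\varrho^{1/2}\Bigl(\|r\Psi\|-\frac{2\|V\|}{\Omega-2\|V\|}\Bigr).
$$
A large fixed $\Omega$ completes the induction step. If $\eta_\alpha=1$, use $(-\infty,-\Omega)$ and interchange creation and annihilation operators.
\end{proof}

\begin{lemma}\label{lem:irr}
A non-zero closed subspace of $\cH$ which is invariant under $e^{-H}$ and all $\chi_\eta$ coincides with $\cH$.
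\end{lemma}

\begin{proof}
The subspace reduces $H$, $V$ and $n_\alpha$, and hence $H_0$. Fix $\alpha$. Let $\mathfrak g$ be the complex Lie algebra of finite rank operators $X$ for which $\sum X_{ii'}c^*_{i\alpha}c_{i'\alpha}$ preserves the subspace. It contains the projections $\Pi_s$ onto the vectors $e^{ish}e_d$, $s\in\R$. For $X\in\mathfrak g$ and $\Pi=\Pi_s$ we have
$$
[\Pi,[\Pi,X]]+[\Pi,X]=2\Pi X-2\Pi X\Pi .
$$
Since $\Pi X\Pi$ is a multiple of $\Pi$, we get $\Pi X\in\mathfrak g$. Thus all products $\Pi_{s_1}\cdots\Pi_{s_p}$ lie in $\mathfrak g$. Taking small increments $s_{i+1}-s_i$, we see that $\mathfrak g$ contains $|e^{ish}e_d\rangle\langle e^{is'h}e_d|$ for all $s,s'$. As $e_d$ is cyclic, the subspace is invariant under all $c^*_\alpha(\varphi)c_\alpha(\varphi')$. These operators act irreducibly in $\cH$.
\end{proof}

\section{A Coulomb gas on the time axis}\label{sec:gas}

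In this section $L$ is fixed. Put $\sh\tau=\frac L\pi\sinh\frac{\pi\tau}L$. For $\tau>0$,
\begin{equation}\label{eq:sh}
\ln\sh\tau=\frac{\pi\tau}L+\ln\frac L{2\pi}-\sum_{j\geq1}\frac{e^{-q_j\tau}}j,\qquad
J(\tau):=-(\ln\sh\tau)''=\sum_{j\geq1}\frac{q_j^2}je^{-q_j\tau}.
\end{equation}

\subsection{Approximation of the free model}
Let $1/\delta$ and $T_\delta$ be positive integers. Inside $(-T_\delta,T_\delta)$ we call the points of $\delta\Z+\delta/4$ \emph{rising} and the points of $\delta\Z-\delta/4$ \emph{falling}. A path is the indicator function $x$ of a union of intervals $[s_p,t_p)$, where $s_1<t_1<\dots<s_l<t_l$, the $s_p$ are rising and the $t_p$ are falling. With $\kappa=\Gamma\delta^2/\pi$, its weight is
\begin{equation}\label{eq:w}
w(x)=\kappa^le^{-\int x}\det\Bigl[\frac1{\sh(t_p-s_{p'})}\Bigr]
=\kappa^le^{-\int x}\prod_{i<i'}\sh(\tau_{i'}-\tau_i)^{e_ie_{i'}}>0 .
\end{equation}
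Here $\tau_1<\dots<\tau_{2l}$ are the jump times and $e_i=\pm1$ are the jumps. The second equality is Cauchy's determinant formula. Let $\PP^\delta$ be the law of $m$ independent paths, each with probability proportional to $w$. We regard them as one path in $\{0,1\}^m$.

\begin{lemma}\label{lem:approx}
One can choose $T_\delta$ so that, as $\delta\to0$, the finite-dimensional distributions of $\PP^\delta$ converge to those of a process $\PP_0$ with
\begin{equation}\label{eq:fdd}
\PP_0(x(\tau_i)=\eta_i,\ i\leq p)=\langle\Phi,\chi_{\eta_1}e^{-(\tau_2-\tau_1)H_0}\chi_{\eta_2}\cdots\chi_{\eta_p}\Phi\rangle,\quad\tau_1<\dots<\tau_p .
\end{equation}
Moreover, for each $s\in\Z$ and all small $\delta$,
\begin{equation}\label{eq:holder}
\E^\delta|x(\tau)-x(s)|\leq C|\tau-s|^{1/2},\qquad\tau\in\R,
\end{equation}
with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
It suffices to take $m=1$.

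\emph{Step 1.} For $t$ falling and $s$ rising, let $M(t,s)=D(t,s)+\kappa/\sh(t-s)$, where
$$
D(t,t-\delta/2)=e^{\delta/2},\qquad D(t,t+\delta/2)=-e^{-\delta/2},
$$
and all other entries of $D$ vanish. Expand $\det M$ by choosing the rows $t_1<\dots<t_l$ and the columns $s_1<\dots<s_l$ in which the second summand is used. The remaining points have to be matched in neighbouring pairs. This is possible, in exactly one way, if and only if $s_1<t_1<\dots<s_l<t_l$.

Let $x$ be the corresponding path. The entry $D(t,t-\delta/2)$ is used exactly when $x=0$ on $(t-\delta/2,t)$. The entry $D(t,t+\delta/2)$ is used exactly when $x=1$ on $(t,t+\delta/2)$, and its minus sign cancels against the sign in the Laplace expansion. Hence $\det M=e^{T_\delta}\sum_xw(x)$. Differentiating in the entries of $D$ and using Jacobi's formula, we see that distinct entries $D(t_i,s_i)$ are all used with probability
\begin{equation}\label{eq:dimer}
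\prod_iD(t_i,s_i)\cdot\det[M^{-1}(s_i,t_{i'})] .
\end{equation}

\emph{Step 2.} For $T_\delta=\infty$, the matrix $M$ maps $e^{i\omega s}$, $|\omega|\leq\pi/\delta$, to $\delta\,\sigma_\delta(\omega)e^{i\omega t}$, where $\sigma_\delta=\sigma_\delta^0-i\theta_\delta$ and
$$
\sigma^0_\delta(\omega)=\frac2\delta\sinh\frac{(1-i\omega)\delta}2,\qquad
\theta_\delta(\omega)=\frac{\Gamma\delta}\pi\sum_{\tau\in\delta(\Z+\frac12)}\frac{\sin\omega\tau}{\sh\tau}.
$$
The coefficients $\delta/\sh\tau$ decrease for $\tau>0$ and are at most $\delta/\tau$. Summation by parts shows that $\theta_\delta$ is uniformly bounded and that $\omega\theta_\delta(\omega)\geq0$. It follows that
$$
|\sigma_\delta(\omega)|\geq|\sigma^0_\delta(\omega)|\geq C^{-1}(1+|\omega|),\qquad
\re\bigl(e^{i\omega\delta/2}\sigma_\delta(\omega)\bigr)\geq1 .
$$
By the last inequality, $M$ has real part at least $\delta$ when row $t$ is identified with column $t-\delta/2$. So the inverses of its finite sections converge strongly. We choose $T_\delta>1/\delta$ so large that, for $|s|,|t|\leq1/\delta$,
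$$
|M^{-1}(s,t)-G_\delta(t-s)|\leq\delta,\qquad
G_\delta(\tau)=\frac1{2\pi}\int_{-\pi/\delta}^{\pi/\delta}\frac{e^{-i\omega\tau}}{\sigma_\delta(\omega)}\,d\omega .
$$

\emph{Step 3.} The inverse of $D$ has the entries $e^{-(t-s)}\1_{t>s}$, and $1/\sigma_\delta-1/\sigma^0_\delta=O((1+\omega^2)^{-1})$. Thus, on $\delta(\Z+\frac12)$,
\begin{equation}\label{eq:G}
G_\delta(\tau)=e^{-\tau}\1_{\tau>0}+r_\delta(\tau),\qquad|r_\delta(\tau)-r_\delta(\tau')|\leq C|\tau-\tau'|^{1/2}.
\end{equation}
The Riemann sums $\theta_\delta(\omega)$ converge to $\Gamma\tanh(\omega L/2)$, so $1/\sigma_\delta(\omega)\to g_L(i\omega)$ by \eqref{eq:g}. By dominated convergence, $G_\delta$ tends uniformly to the function
$$
G(\tau)=\1_{\tau>0}\int_{\lambda>0}e^{-\lambda\tau}d\rho_L(\lambda)-\1_{\tau<0}\int_{\lambda<0}e^{-\lambda\tau}d\rho_L(\lambda),
$$
which is the time-ordered two-point function of $d$ and $d^*$ in $\Phi$.

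\emph{Step 4.} All times below are at most $1/\delta-1$ in modulus. Put $\nu=-r_\delta(0)$. By \eqref{eq:dimer} and \eqref{eq:G}, $\E^\delta x(\tau)=\nu+O(\delta^{1/2})$ on both kinds of intervals between neighbouring points. At a given point the path can jump in one direction only, so it jumps there with probability $O(\delta^{1/2})$. For distinct $\tau,s\in\delta\Z$ with $|\tau-s|\leq1$, the same formulas give
$$
\E^\delta x(\tau)x(s)=\nu^2+\nu(1-\nu)+O(|\tau-s|^{1/2}).
$$
These facts imply \eqref{eq:holder}, because its left side vanishes for $|\tau-s|<\delta/4$ and is trivially bounded for $|\tau-s|>1$. Finally, for distinct real $\tau_i$ we get $\E^\delta\prod x(\tau_i)\to\det[-G(\tau_{i'}-\tau_i-0)]$. By Wick's theorem this is equivalent to \eqref{eq:fdd}.
\end{proof}

By Lemma~\ref{lem:apriori}(i) the process $\PP_0$ is stochastically continuous, and we take a measurable version of it. Expanding both sides in powers of the potential, we obtain from \eqref{eq:fdd} the Feynman--Kac formula: the expectation of $\exp(-\int V(\tau,x(\tau))\,d\tau)$ is the vacuum expectation of the ordered exponential of $-(H_0+V(\tau,n))$.

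We identify a path with the functions $\1_{x(\cdot)=\eta}$, taken in the unit ball of $L^\infty(\R)$ with its weak-$*$ topology, together with the sequence $(x(s))_{s\in\Z}$. This places all paths in a compact metrisable space. Polynomials in the $x(s)$ and in the integrals of $\1_{x(\cdot)=\eta}$ against $L^1$ functions are dense among its continuous functions. Hence convergence of finite-dimensional distributions implies weak convergence on this space.

\subsection{Reflection}
Let $(\vartheta x)(\tau)=x(-\tau)$. For functionals $F,F'$ of the path on $[0,\infty)$, put $B(F,F')=\E_0[F(\vartheta x)F'(x)]$.

\begin{lemma}\label{lem:refl}
Let $f$, $\Lambda$ be as in \eqref{eq:f}, let $v\in\R^m$, and put $\ell(x)=\int_0^\infty f(\tau)\,v\cdot x(\tau)\,d\tau$. For real continuous $F$, $F'$,
$$
B(F,F')^2\leq e^{|v|^2\Lambda}\,B(Fe^\ell,Fe^\ell)\,B(F'e^{-\ell},F'e^{-\ell}).
$$
\end{lemma}

\begin{proof}
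It suffices to prove this for $\PP^\delta$. Split a path into the halves $y(\tau)=x(-\tau)$ and $z(\tau)=x(\tau)$, $\tau\geq0$. They range over the same set and have a common initial value $\eta$. Put $X_j(z)=q_j\int_0^\infty e^{-q_j\tau}z(\tau)\,d\tau$. Insert \eqref{eq:sh} into the factors of \eqref{eq:w} which link the two halves and integrate by parts. The weight takes the form
$$
\tilde w(y)\tilde w(z)\,\1_{y(0)=z(0)}\exp\Bigl(\sum_j\frac1j(X_j(y)-\eta)\cdot(X_j(z)-\eta)\Bigr).
$$
It can therefore be written as $k(y,z)e^{\langle X(y),X(z)\rangle}$, where $k$ is a positive semi-definite kernel and $X=(j^{-1/2}X_j)_{j\in\cS}$. With $\zeta=(j^{-1/2}v)_{j\in\cS}$ we have $\ell=\langle\zeta,X\rangle$, $\|\zeta\|^2=|v|^2\Lambda$, and
$$
\langle X(y),X(z)\rangle=\langle X(y)+\tfrac12\zeta,X(z)-\tfrac12\zeta\rangle+\tfrac12\ell(y)-\tfrac12\ell(z)+\tfrac14\|\zeta\|^2 .
$$
Apply the Cauchy--Schwarz inequality for the product of the positive semi-definite kernels $k$ and $e^{\langle\cdot,\cdot\rangle}$. The two squared norms are $e^{\|\zeta\|^2/4}B(Fe^\ell,Fe^\ell)$ and $e^{\|\zeta\|^2/4}B(F'e^{-\ell},F'e^{-\ell})$. The claim follows.
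\end{proof}

\subsection{Exchange}
Let $I=[s,t)$ with $s\in\Z$ and $t\in\Z\cup\{\infty\}$. For two paths $x,y$, let $x^I$, $y^I$ be the paths obtained by exchanging them on $I$. Let $\cM_I$ be the event that $x=y$ at the finite endpoints of $I$. With $u=x-y$, define
$$
\cC_I=\sum_{j\geq1}\frac{\cC_{I,j}}j,\qquad
\cC_{I,j}=q_j^2\int_I\int_{\R\setminus I}e^{-q_j|\tau-\tau'|}\,u(\tau)\cdot u(\tau')\,d\tau'd\tau .
$$
Each $\cC_{I,j}$ is a continuous functional. Suppose that the laws of $x$ and $y$ satisfy \eqref{eq:holder} at the finite endpoints $r$ of $I$. On $\cM_I$ we have $|u(\tau)|\leq|x(\tau)-x(r)|+|y(\tau)-y(r)|$, so $\E[\1_{\cM_I}|\cC_{I,j}|]\leq Cq_j^{-1/2}$. Consequently
\begin{equation}\label{eq:uv}
\E\Bigl[\1_{\cM_I}\sum_{q_j>\Omega}\frac{|\cC_{I,j}|}j\Bigr]\leq C\Omega^{-1/2},\qquad\Omega\geq1,
\end{equation}
where $C$ depends only on $m$ and on the constant in \eqref{eq:holder}. In particular, $\cC_I$ is almost surely finite on $\cM_I$.

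\begin{lemma}\label{lem:swap0}
For every Borel function $F\geq0$ of two paths,
$$
\E_0\otimes\E_0\bigl[\1_{\cM_I}e^{-\cC_I}F(x^I,y^I)\bigr]\leq\E_0\otimes\E_0\bigl[F(x,y)\bigr].
$$
\end{lemma}

\begin{proof}
Consider first $\PP^\delta$. The exchange is an involution of $\cM_I$. In the product of the two weights \eqref{eq:w}, it affects only the factors linking a jump inside $I$ with a jump outside. The logarithm of these factors is bilinear in the jumps, so it changes by
$$
-\int_I\int_{\R\setminus I}\ln\sh|\tau-\tau'|\,du(\tau')\cdot du(\tau)
=-\int_I\int_{\R\setminus I}J(|\tau-\tau'|)\,u(\tau)\cdot u(\tau')\,d\tau'd\tau=-\cC_I .
$$
There are no boundary terms, since $u$ vanishes near the endpoints of $I$ and near infinity. Thus the exchange multiplies the weight by $e^{-\cC_I}$, which proves the inequality for $\PP^\delta$.

To pass to the limit, let $F$ be continuous and replace $e^{-\cC_I}$ by $\min\{e^{-\cC_I},N\}$. This is a bounded Lipschitz function of $\cC_I$. By \eqref{eq:uv} we may replace $\cC_I$ in it by a partial sum, with an error that is small uniformly in $\delta$. So we can let $\delta\to0$, and then $N\to\infty$. Finally, an inequality between finite measures which holds on continuous $F\geq0$ holds on all Borel $F\geq0$.
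\end{proof}

\section{The path measure of the ground state}\label{sec:measure}

\subsection{Construction}
We first show that $P\Phi\neq0$. By Lemma~\ref{lem:irr}, the vectors $\varphi=\chi_{\eta_1}e^{-K}\cdots\chi_{\eta_p}e^{-K}\Phi$ span $\cH$. Dropping the indicator functions in the Feynman--Kac formula gives $\|e^{-TK}\varphi\|\leq\|e^{-(T+p)K}\Phi\|$. Hence $\|P\varphi\|\leq\|P\Phi\|$, and $P\Phi=0$ would force $P=0$.

Put $\Psi=P\Phi/\|P\Phi\|$. Let $\PP_{V,T}$ be the probability measure proportional to $\exp(-\int_{-T}^TV(x(\tau))\,d\tau)\,\PP_0$. As $T\to\infty$, its finite-dimensional distributions converge to those of a stationary, reflection invariant process $\PP_V$. They are given by \eqref{eq:fdd} with $(\Phi,H_0)$ replaced by $(\Psi,K)$. By Lemma~\ref{lem:apriori}(i), $\PP_V$ satisfies \eqref{eq:holder} uniformly in $L$. For fixed $L$, the same lemma gives \eqref{eq:holder} for $\PP_{V,T}$, uniformly in large $T$.

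\begin{lemma}\label{lem:swap}
Let $I$ be bounded, or let $V=V'$. Put $W=V-V'$. For every Borel $F\geq0$,
$$
\E_V\otimes\E_{V'}\bigl[\1_{\cM_I}e^{-\cC_I}F(x^I,y^I)\bigr]
\leq\E_V\otimes\E_{V'}\Bigl[F(x,y)\,e^{\int_I(W(x(\tau))-W(y(\tau)))\,d\tau}\Bigr].
$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:swap0} to $F$ multiplied by
$$
\exp\Bigl(-\int_{-T}^T\bigl(V(x)+V'(y)\bigr)d\tau+\int_I\bigl(W(x)-W(y)\bigr)d\tau\Bigr).
$$
For large $T$, this factor evaluated at $(x^I,y^I)$ equals $\exp(-\int_{-T}^T(V(x)+V'(y))\,d\tau)$. We obtain the claim for $\PP_{V,T}\otimes\PP_{V',T}$. The limit $T\to\infty$ is taken exactly as the limit $\delta\to0$ in Lemma~\ref{lem:swap0}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aim}\,{\rm(i)}]
We show that $(x(s))_{s\in\Z}$ is ergodic under $\PP_V$. Take a function of finitely many $x(s)$, and let $G^+$ and $G^-$ be its forward and backward Birkhoff limits. They exist and coincide almost surely. Apply Lemma~\ref{lem:swap} with $V'=V$ and $I=[0,\infty)$, taking for $F$ the indicator of the null event that this fails for the first path. We find that $G^-(x)=G^+(y)$ almost surely on $\{x(0)=y(0)=0\}$. So $G^+$ is almost surely constant on $\{x(0)=0\}$ and, being shift invariant, on $\bigcup_s\{x(s)=0\}$.

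This union has probability one, because the compact operator $(1-\chi_0)e^{-K}(1-\chi_0)$ has norm less than $1$. Indeed, otherwise $\chi_0$ would annihilate a ground state, contrary to Lemma~\ref{lem:apriori}(ii). Ergodicity follows.

Now let $\varphi=\chi_{\eta_1}e^{-K}\chi_{\eta_2}\cdots e^{-K}\chi_{\eta_p}\Psi$, and let $A$ be the corresponding cylinder event, so that $\PP_V(A)=\langle\Psi,\varphi\rangle$. Then $\langle\varphi,e^{-sK}\varphi\rangle$ is the joint probability of $\vartheta A$ and of $A$ shifted by $s$. Averaging over $s\in\mathbb N$ gives $\|P\varphi\|^2=|\langle\Psi,\varphi\rangle|^2$. Thus $P\varphi$ is a multiple of $\Psi$. By Lemma~\ref{lem:irr} these $\varphi$ span $\cH$, so $P$ has rank one.
\end{proof}

\subsection{The cost of an exchange}
Let $\Xi(V)$ be the subdifferential at $0$ of the convex function $\mu\mapsto-e(V_\mu)$. It is a compact convex set, and it is a single point exactly when $V$ is regular. We have $\E_Vx(0)=\langle\Psi,n\Psi\rangle=-\nabla_\mu E_L(V_\mu)|_{\mu=0}$. Gradients of convex functions converge at the points where the limit function is differentiable. Therefore
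\begin{equation}\label{eq:occ}
\E_Vx(0)\to\xi(V)\quad\text{as }L\to\infty,\qquad\text{if $V$ is regular.}
\end{equation}

\begin{lemma}\label{lem:glue}
Let $L_\nu\to\infty$, $V_\nu\to V$ and $V'_\nu\to V'$. Let $x$, $y$ be independent, with laws $\PP_{V_\nu}$, $\PP_{V_\nu'}$ in the box $L_\nu$. Assume that $\E x(0)\to\xi$ and $\E y(0)\to\xi'$, where $\xi$, $\xi'$ are extreme points of $\Xi(V)$, $\Xi(V')$. Then for each $\eps\in(0,1)$ there are $R\in\mathbb N$ and $C_\eps$ with the following property. For all large $\nu$ and every bounded $I=[s,t)$, there is an event in $\cM_I$, of probability at least $1/C_\eps$, on which
\begin{enumerate}[\rm(a)]
\item the averages of $x$ and $y$ over any interval of length at least $R$ with an endpoint at $s$ or $t$ are within $\eps$ of $\xi$ and $\xi'$, respectively;
\item $\cC_I\leq2(|\xi-\xi'|^2+C\eps)\ln\min\{t-s,L_\nu\}+C_\eps$, where $C$ depends only on $m$.
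\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:apriori}(ii),
$$
\PP(x(s)=x(t)=0)=\langle\chi_0\Psi,e^{-(t-s)K}\chi_0\Psi\rangle\geq\|\chi_0\Psi\|^4\geq1/C,
$$
and likewise for $y$. So $\PP(\cM_I)\geq p_0>0$, uniformly in $\nu$ and $I$.

Let $\bar x_r$ be the average of $x$ over $[0,r]$. By the Feynman--Kac formula,
$$
\limsup_{\nu\to\infty}\frac1r\ln\E e^{r\mu\cdot\bar x_r}\leq e(V)-e(V_\mu)=\max_{\zeta\in\Xi(V)}\mu\cdot\zeta+o(|\mu|),\qquad\mu\to0 .
$$
Consider any limit of the laws of $\bar x_r$, taken first as $\nu\to\infty$ and then as $r\to\infty$. By Chebyshev's inequality it is supported in $\Xi(V)$. Its mean is the extreme point $\xi$, so it is the point mass at $\xi$. Hence we can fix $r$ such that
$$
\E|\bar x_r-\xi|\leq\eps p_0/64\qquad\text{for all large }\nu .
$$
Apply the maximal ergodic inequality to the averages over consecutive blocks of length $r$. With probability at least $1-p_0/32$, all $\bar x_{ir}$, $i\in\mathbb N$, are within $\eps/2$ of $\xi$. Then $|\bar x_{r'}-\xi|\leq\eps$ for all $r'\geq R$, if $R/r$ is large enough. The same holds for both paths, both endpoints and both directions. Thus (a) fails with probability at most $p_0/4$.

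By \eqref{eq:uv} and Markov's inequality, after discarding a further part of $\cM_I$ of probability at most $p_0/4$, the terms with $q_j>1$ contribute at most a constant to $\cC_I$. The remaining event has probability at least $p_0/2$, and we verify (b) on it.

We have $\cC_{I,j}=O(q_j|I|)$. By \eqref{eq:sums}, the terms with $q_j\leq1/|I|$ contribute $O(1)$. For the other terms put $U_j^\pm(z)=q_j\int_0^\infty e^{-q_j\tau}u(z\pm\tau)\,d\tau$. Then
$$
\cC_{I,j}=U_j^-(s)\cdot U_j^+(s)+U_j^-(t)\cdot U_j^+(t)+O(e^{-q_j|I|}).
$$
Now $U_j^\pm(z)$ is the mean, with respect to the probability measure $q_j^2r'e^{-q_jr'}dr'$, of the average of $u$ between $z$ and $z\pm r'$. By (a), it lies within $2\eps+Cq_jR$ of $\xi-\xi'$. Sum over $1/|I|<q_j\leq1$ with the weights $1/j$. Using \eqref{eq:sums} and $\sum_{q_j\leq1}q_j/j\leq1$, we obtain (b).
\end{proof}

\section{Putting the bounds together}\label{sec:final}

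\begin{proof}[Proof of Theorem~\ref{thm:aim}\,{\rm(ii)}]
The convergence of the occupations is \eqref{eq:occ}. Put $\gamma=|\xi-\xi'|^2$. It suffices to prove \eqref{eq:xray}, because $Z_L(t)\to|\langle\Psi_L,\Psi_L'\rangle|^2$ as $t\to\infty$. Since $Z_L$ is monotone, we may take $t\in\mathbb N$.

\emph{Upper bound.} For $T>t$ let
\begin{align*}
F&=\exp\Bigl(-\int_0^t(V(x)-E)\,d\tau-\int_t^{t+T}(V'(x)-E')\,d\tau\Bigr),\\
F'&=\exp\Bigl(-\int_0^T(V'(x)-E')\,d\tau\Bigr),
\end{align*}
where $E'=E_L(V')$. We write $K'=H'-E'$ and $\beta=|\langle\Phi,\Psi_L'\rangle|^2>0$. As $T\to\infty$,
$$
B(F,F')=\langle e^{-tK}e^{-TK'}\Phi,e^{-TK'}\Phi\rangle\to\beta Z_L(t).
$$
We apply Lemma~\ref{lem:refl} with $v=\xi'-\xi$. By \eqref{eq:sums}, $\int_{t/2}^\infty f\leq2$. Since $F$ and $F'$ are positive, we may restrict the integral defining $\ell$ to $[0,t/2]$ at the price of a constant factor.

On $[0,t/2]$, the factor $e^\ell$ replaces $V$ by $V_{f(\tau)v}$. The norm of the corresponding ordered exponential is at most $\exp\int_0^{t/2}(E-E_L(V_{f(\tau)v}))\,d\tau$. Lemma~\ref{lem:int} therefore gives
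\begin{align*}
B(Fe^\ell,Fe^\ell)&\leq e^{2\Lambda v\cdot\xi+o(\Lambda)}\|e^{-tK/2}e^{-TK'}\Phi\|^2,\\
B(F'e^{-\ell},F'e^{-\ell})&\leq e^{-2\Lambda v\cdot\xi'+o(\Lambda)}\|e^{-(T-t/2)K'}\Phi\|^2 .
\end{align*}
As $T\to\infty$, the two squared norms tend to $\beta Z_L(t)$ and $\beta$. Hence $Z_L(t)^2\leq e^{-\gamma\Lambda+o(\Lambda)}Z_L(t)$, that is,
\begin{equation}\label{eq:upper}
Z_L(t)\leq\min\{t,L\}^{-\gamma+o(1)} .
\end{equation}
The same bound holds for $Z_L'(t)=\langle\Psi_L,e^{-tK'}\Psi_L\rangle$.

\emph{Lower bound.} Take $I=[0,t)$ and $F=1$ in Lemma~\ref{lem:swap}. The right side there equals
$$
\langle\Psi_L,e^{-t(H'-E)}\Psi_L\rangle\,\langle\Psi_L',e^{-t(H-E')}\Psi_L'\rangle=Z_L'(t)Z_L(t).
$$
By \eqref{eq:occ}, Lemma~\ref{lem:glue} applies with $V_\nu=V$ and $V_\nu'=V'$ along any sequence $L_\nu\to\infty$. It bounds the left side from below, and we get
$$
Z_L(t)Z_L'(t)\geq\min\{t,L\}^{-2\gamma-o(1)} .
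$$
Dividing by the bound \eqref{eq:upper} for $Z_L'(t)$, we obtain \eqref{eq:xray}.
\end{proof}

Part (iii) rests on the following statement, which holds for every $m$.

\begin{lemma}\label{lem:gap}
All extreme points of $\Xi(V)$ lie in the open cube $(0,1)^m$. Any two distinct extreme points $\xi$, $\xi'$ satisfy $|\xi-\xi'|^2\geq2$.
\end{lemma}

\begin{proof}
The subdifferential of a finite convex function at a point is the convex hull of the limits of its gradients at nearby points of differentiability \cite[Theorem 25.6]{Ro}. So every extreme point of $\Xi(V)$ is a limit of vectors $\xi(V_\mu)$ with $\mu\to0$. By \eqref{eq:occ} and Lemma~\ref{lem:apriori}(ii), it lies in $(0,1)^m$. A diagonal choice also gives sequences $L_\nu\to\infty$ and $V_\nu,V_\nu'\to V$ as in Lemma~\ref{lem:glue}, with the limits $\xi$ and $\xi'$.

Put $\gamma=|\xi-\xi'|^2$, take $\eps<\frac12|\xi-\xi'|$, and let $R$ be as in that lemma. Let $T>R$ be an integer, and consider integers $s\in[-2T,-T]$ and $t\in[T,2T]$. Let $A_{s,t}$ be the set of paths such that, for all $r\in[R,T]$,
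\begin{itemize}
\item the averages over $[s-r,s]$ and $[t,t+r]$ are within $\eps$ of $\xi$;
\item the averages over $[s,s+r]$ and $[t-r,t]$ are within $\eps$ of $\xi'$.
\end{itemize}
Define $A_{s,t}'$ in the same way, with $\xi$ and $\xi'$ interchanged.

Suppose that a path lies in both $A_{s,t}$ and $A_{\tilde s,\tilde t}$. Then $|s-\tilde s|<R$, for otherwise its average between $s$ and $\tilde s$ would be within $\eps$ of both $\xi$ and $\xi'$. Similarly, $|t-\tilde t|<R$. So a path lies in at most $R^2$ of the sets $A_{s,t}$, and the same is true for the sets $A'_{s,t}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:entropy}
\sum_{s,t}\bigl(\PP_{V_\nu}(A_{s,t})\,\PP_{V_\nu'}(A'_{s,t})\bigr)^{1/2}\leq R^2 .
\end{equation}

On the event of Lemma~\ref{lem:glue} for $I=[s,t)$, we have $x^I\in A_{s,t}$ and $y^I\in A_{s,t}'$. Take $\nu$ so large that $T\|V_\nu-V_\nu'\|\leq1$. Lemma~\ref{lem:swap}, with $F$ the indicator of $A_{s,t}\times A_{s,t}'$, then shows that each term in \eqref{eq:entropy} is at least $C_\eps^{-1}T^{-\gamma-C\eps}$, with a new constant $C_\eps$. There are more than $T^2$ terms, so $T^{2-\gamma-C\eps}\leq C_\eps R^2$. Letting $T\to\infty$ and then $\eps\to0$, we find $\gamma\geq2$.
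\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aim}\,{\rm(iii)}]
For $m\leq2$, any two points of $(0,1)^m$ are at distance less than $\sqrt2$. By Lemma~\ref{lem:gap}, the compact convex set $\Xi(V)$ has only one extreme point. Hence it is a single point.
\end{proof}

\begin{remark}\label{rem:pos}
Let $v\neq0$. Second order perturbation theory gives
$$
-\frac{d^2}{ds^2}E_L(V_{sv})=2\int_0^\infty\operatorname{Cov}\bigl(v\cdot x(0),v\cdot x(\tau)\bigr)\,d\tau,
$$
where the covariance is taken under $\PP_{V_{sv}}$. The integrand is non-negative by the spectral theorem. For $0\leq s\leq1$, Lemma~\ref{lem:apriori} shows that it is at least $C^{-1}-C\tau^{1/2}$. So the second derivative is bounded away from zero, uniformly in $L$. Consequently $v\cdot(\xi(V_v)-\xi(V))>0$ whenever $V$ and $V_v$ are regular. In the model \eqref{eq:aim}, every shift of the levels therefore produces an orthogonality catastrophe.
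\end{remark}

\end{document}
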